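\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Sp}{Sp}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\cP{\mathcal P}\def\cO{\mathcal O}\def\cM{\mathcal M}
\def\CP{\mathbb{CP}^2}\def\CPb{\overline{\mathbb{CP}}{}^2}

\begin{document}
\title{Flat cycles and the diffeomorphism groups of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, simply connected, smooth $4$-manifold whose intersection form is indefinite, with signature $|\sigma|>8$. We show that no finite index subgroup of the isometry group of the form lifts to $\Diff(M)$, even up to coherent homotopy. The obstruction is carried by flat tori in a locally symmetric space, and the bound $8$ is sharp. A degenerate case of the same intersection count gives a simply connected $4$-manifold whose mapping class group is not residually finite.
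\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed, oriented, simply connected, smooth $4$-manifold. Write $L=H^2(M;\Z)$ for its intersection lattice, $\sigma=b^+-b^-$ for the signature, and $\Mod(M)=\pi_0\Diff(M)$. Often most isometries of $L$ come from diffeomorphisms. All of them do for $p\CP\#q\CPb$ with $p,q\geq2$ \cite{wall}, and a subgroup of index two does for the K3 surface. The Nielsen realization problem asks whether these diffeomorphisms can be chosen compatibly with the group law. Torsion is known to get in the way, so, as in Morita's theorem for surfaces \cite{morita}, the robust question is the virtual one:
\begin{center}
\emph{Does $\Diff(M)\to\OO(L)$ split over a subgroup of finite index?}
\end{center}
One can ask for less than a splitting. A \emph{homotopy section} over $\Lambda<\OO(L)$ is a lift of $B\Lambda\to B\OO(L)$ to $B\Diff(M)$, that is, an $M$-bundle over $B\Lambda$ with the given monodromy on cohomology. Every splitting gives one. We answer both forms of the question when $|\sigma|>8$.

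\begin{thm}\label{main}
Suppose that $p=\min(b^+,b^-)\geq1$ and $|\sigma|>8$. Then $\OO(L)$ has a subgroup $A\cong\Z^p$ such that there is no homotopy section over any finite index subgroup of $A$. In particular, there is neither a splitting nor a homotopy section over any finite index subgroup of $\OO(L)$.
\end{thm}

The method comes from Avramidi and Nguyen-Phan \cite{AN}, who detect flat tori in the homology of congruence subgroups of $\mathrm{SL}_m\Z$ by intersecting them with rational subspaces of complementary dimension. We choose these subspaces to be walls of Seiberg--Witten theory. There are three steps.
\begin{itemize}
\item[1)] In the symmetric space of $\OO(L)$ we arrange for a periodic flat $X$ to cross, in one point, the wall $Y_c$ of a characteristic vector $c$ with $c\cdot c=\sigma+8$.
\item[2)] We pass to a congruence cover in which the flat torus meets the wall only in points of one sign.
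\item[3)] We show that the base of a smooth $M$-bundle has intersection number zero with the wall, because the intersection points bound a compact one-dimensional moduli space.
\end{itemize}

Using several flats at once gives a homological statement. Orient $M$ so that $p=b^+$. Let $\Gamma<\OO(L)$ be the index two subgroup preserving the orientation of maximal positive subspaces. Let $\Gamma(n)$ be its principal congruence subgroup of level $n$, and $\Diff(M;n)$ the preimage of $\Gamma(n)$ in $\Diff(M)$.

\begin{thm}\label{growth}
Under the hypotheses of Theorem \ref{main}, for every $N$ there is $n_0$ such that, for all multiples $n$ of $n_0$, flat tori span a subspace of dimension at least $N$ in the cokernel of
\[
H_p(B\Diff(M;n);\Q)\longrightarrow H_p(\Gamma(n);\Q).
\]
\end{thm}

\begin{cor}\label{examples}
\begin{enumerate}
\item For $M=2\CP\#q\CPb$ with $q\geq11$, the surjection $\Mod(M)\to\OO(L)$ does not split over any finite index subgroup.
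\item For the K3 surface, $\Mod(M)$ has a subgroup $\Z^3$ no finite index subgroup of which is the monodromy of a smooth bundle over a $3$-torus. So $B\Diff(M)\to B\Mod(M)$ has no section over any finite index subgroup.
\end{enumerate}
\end{cor}

The bound $8$ cannot be lowered, and for blow-ups of the plane the answer is complete.

\begin{thm}\label{rational}
For $M=\CP\#q\CPb$, the map $\Diff(M)\to\OO(L)$ splits over a subgroup of finite index if and only if $q\leq9$.
\end{thm}

Step 3) also applies to a cycle that lies inside a wall. Combined with a theorem of Deligne, this has the following consequence.

\begin{thm}\label{rf}
There is a smooth manifold $M$ homeomorphic to $2\CP\#11\CPb$ for which $\Mod(M)$ is not residually finite.
\end{thm}

\begin{rem}
We do not decide the virtual question when $p\geq2$ and $|\sigma|\leq8$.
\end{rem}

\subsection*{Related work}
For blow-ups of the plane, where $p=1$, Theorem \ref{main} goes back to Friedman and Morgan \cite{FM}. They showed that the image of $\Diff(M)$ has infinite index once $q\geq10$. Wall's theorem rules out this behavior for $p\geq 2$. What we show is that the obstruction survives, in degree $p$.

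Giansiracusa, Kupers and Tshishiku \cite{GKT} proved that $\Diff(M)\to\Mod(M)$ does not split for the K3 surface. For large $p$, the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH} excludes splittings over finite index subgroups of $\OO(L)$. Both arguments need a group action, and neither addresses homotopy sections or abelian subgroups. Gauge-theoretic obstructions were found by Baraglia and Konno \cite{BK} for K3, and by Baraglia \cite{Bmcg}, who showed that the surjection in Corollary \ref{examples}(1) does not split over all of $\OO(L)$. These results use finite subgroups.

The closest result to step 3) is Baraglia's theorem \cite{Bcon} that the Euler class of the bundle $H^+$ vanishes when the monodromy fixes a spin$^c$ structure with $c\cdot c>\sigma$. For even $p$, the last sentence of Theorem \ref{main} can also be deduced from that theorem, with a hyperbolic manifold as the base. This route is not available for tori, or for odd $p$ as in the K3 case, since the rational Euler class is then zero. Step 3) is a wall-crossing argument in the sense of Li and Liu \cite{LL}, summed over an orbit of spin$^c$ structures as in Ruberman \cite{rub}.

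Tshishiku \cite{tsh} carried the method of \cite{AN} over to $\OO(p,q)$ with $p$ odd, and used it to produce \emph{nonzero} characteristic classes of manifold bundles. Theorem \ref{growth} says that in dimension four arbitrarily many classes of this kind vanish. We give a direct proof of steps 1) and 2) for all $p$.

The mapping class behind Theorem \ref{rf} comes from the Milnor fibration of $x^2+y^3+z^7$. Such monodromies were shown to have infinite order in \cite{KLMM}. Deligne's theorem was applied to mapping class groups of high-dimensional manifolds by Krannich and Randal-Williams \cite{KRW}.

\section{Flats and walls}
Until Section \ref{proofs} we assume that $p=b^+\geq1$ and $\sigma<-8$, and we put $q=b^-$.

\subsection*{The symmetric space}
Let $D$ be the space of maximal positive definite subspaces $P\subset L\otimes\R$. It is contractible. Fix an orientation of its tautological bundle $\cP$. A vector $v\in L$ defines a section $v^+$ of $\cP$ by orthogonal projection. If $v\cdot v<0$, this section vanishes transversally along the \emph{wall}
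\[
Y_v=\{P\in D\mid P\subset v^\perp\}.
\]
So $Y_v$ is a co-oriented, totally geodesic submanifold of codimension $p$. For each $P$ the form $2\,v^+\!\cdot v^+-v\cdot v$ is positive definite. This gives the following finiteness property.
\begin{itemize}
\item[($\star$)] Given $m$, a constant $C$ and a compact set $K\subset D$, only finitely many $v\in L$ with $v\cdot v=m$ satisfy $|v^+|\leq C$ somewhere on $K$.
\end{itemize}

\subsection*{Intersection numbers}
Let $\Lambda<\Gamma$ be torsion free. Let $\cO\subset L$ be a $\Lambda$-invariant set of vectors which all have the same negative square. By ($\star$), the walls $Y_v$ with $v\in\cO$ form a locally finite family. They define a class
\[
w(\cO)\in H^p(\Lambda\backslash D;\Z)=H^p(\Lambda;\Z).
\]

Here is how to evaluate it on a closed oriented $p$-manifold $B$ with a homomorphism $\pi_1B\to\Lambda$. Choose an equivariant map $\widetilde B\to D$. This is the same as a maximal positive subbundle $\cP_B$ of the flat bundle with fibre $L\otimes\R$. Let
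\[
B_\cO=\widetilde B\times_{\pi_1B}\cO
\]
be the covering space of $B$ with fibre $\cO$. The pullback of $\cP_B$ to $B_\cO$ has the tautological section $v^+$, and $|v^+|$ is a proper function by ($\star$). Then $\langle w(\cO),B\rangle$ is the signed number of zeros of any section that has nondegenerate zeros and stays a bounded distance from $v^+$.

\subsection*{Rational flats}
Let $W_1,\dots,W_p\subset L\otimes\Q$ be mutually orthogonal planes, each isometric to $\Q(\sqrt2)$ with a rational multiple of the norm form. Their sum $W$ has signature $(p,p)$, so $W^\perp$ is negative definite and nonzero. The set
\[
X=\{\ell_1\oplus\dots\oplus\ell_p\mid \ell_k\subset W_k\otimes\R\mbox{ a positive line}\}
\]
is a $p$-dimensional flat in $D$. We call it a \emph{rational flat}.

Let $a_k$ act on $W_k$ as multiplication by a power $\epsilon_k\neq1$ of the unit $3+2\sqrt2$, and on $W_k^\perp$ as the identity. For suitable powers, each $a_k$ preserves $L$. The group
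\[
A=\langle a_1,\dots,a_p\rangle\cong\Z^p
\]
lies in $\Gamma$ and acts cocompactly on $X$ by translations. We write $v_k$ and $v_\perp$ for the projections of a vector $v$ to $W_k$ and $W^\perp$.

\section{The crossing lemma}
\begin{lem}\label{cross}
If $v_k\cdot v_k<0$ for every $k$, then $Y_v$ meets $X$ transversally in exactly one point. The sign of this intersection is the same for all vectors in the orbit $Av$.
\end{lem}
\begin{proof}
Choose an orthogonal basis $e_k,f_k$ of $W_k\otimes\R$ with squares $1$ and $-1$. The flat is parametrized by $t\in\R^p$, with $\ell_k$ spanned by $x_k=e_k\cosh t_k+f_k\sinh t_k$. Write $v_k=\alpha_ke_k+\beta_kf_k$. Along $X$,
\[
v^+=\sum_k(\alpha_k\cosh t_k-\beta_k\sinh t_k)\,x_k .
\]
Since $|\beta_k|>|\alpha_k|$, the $k$-th coefficient has exactly one zero, and its derivative there has the sign of $-\beta_k$. The group $A$ preserves each component of the negative cone of $W_k\otimes\R$, so it preserves the sign of $\beta_k$.
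\end{proof}

When the hypothesis of the lemma holds, we say that $Y_v$ \emph{crosses} $X$. It is a linking condition at infinity: $v$ takes opposite signs on the two ends $e_k\pm f_k$ of each geodesic factor of $X$.

\begin{lem}\label{exist}
There is a characteristic vector $c\in L$ with $c\cdot c=\sigma+8$, and a rational flat which $Y_c$ crosses.
\end{lem}
\begin{proof}
We use the classification of indefinite unimodular forms. If $L$ is odd, diagonalize it and take $c=(3,1,\dots,1)$, with the $3$ in a positive coordinate. If $L$ is even, it has a hyperbolic summand, and so contains a vector $\delta$ whose square is the even integer $(\sigma+8)/4$. Take $c=2\delta$. In both cases $c\cdot c=\sigma+8<0$.

Choose a $p$-dimensional negative definite subspace $F\subset L\otimes\Q$ containing $c$. Rational orthogonal bases of $F$ are dense among real ones, so we can pick one, $f_1',\dots,f_p'$, with every $c\cdot f_k'\neq0$. Now choose successively orthogonal rational vectors $e_k'\in F^\perp$ with
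\[
e_k'\cdot e_k'=-2\,f_k'\cdot f_k'.
\]
This is possible by Meyer's theorem, because at each step the available space is indefinite and has dimension greater than $q-p>8$. Let $W_k$ be the span of $e_k'$ and $f_k'$. Then $c_k$ is a nonzero multiple of $f_k'$, so it has negative square.
\end{proof}

\subsection*{A triangular arrangement}
Fix $c$ and $X$ as in Lemma \ref{exist}. Let
\[
S=\{v\in L\mid v\cdot v=c\cdot c,\ Y_v\cap X\neq\emptyset\}.
\]
By ($\star$) and the compactness of $A\backslash X$, the set $S$ is a finite union of $A$-orbits.

\begin{prp}\label{pattern}
For every $N$ there are $\gamma_1,\dots,\gamma_N\in\Gamma$ such that the wall of $\gamma_jc$ crosses $\gamma_jX$, and is disjoint from $\gamma_iX$ for $i<j$.
\end{prp}
\begin{proof}
The crossing holds for any $\gamma_j$. Since $A$ acts trivially on $W^\perp\neq0$, the projection $v_\perp$ takes only finitely many values on $S$. So $S$ lies in finitely many affine hyperplanes. By Borel's density theorem, $\Gamma c$ is Zariski dense in the irreducible quadric $\{v\cdot v=c\cdot c\}$. We can therefore choose $\gamma_j$ inductively with $\gamma_jc\notin\gamma_1S\cup\dots\cup\gamma_{j-1}S$.
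\end{proof}

\section{Passing to a congruence cover}
In a quotient of $D$, translates of a wall can create new intersections with the flat. The next lemma lets us remove them.

\begin{lem}\label{closed}
If $u,v\in L$ and $u\notin Av$, then $u\notin Av+nL$ for some $n\geq1$.
\end{lem}
\begin{proof}
Suppose not. Then $u$ lies in the closure of $Av$ in $L\otimes\widehat\Z$. Projecting to $W^\perp$ gives $u_\perp=v_\perp$. Projecting to $W_k=\Q(\sqrt2)$ shows that $u_k$ lies in the closure of $\epsilon_k^{\Z}v_k$ in the finite adeles of $\Q(\sqrt2)$.

If $v_k=0$, then $u_k=0$. Otherwise $u_k/v_k$ lies in the closure of $\epsilon_k^\Z$. It is then a unit at every finite place, and hence a unit of $\Z[\sqrt2]$. By Chevalley's theorem \cite{chev}, every finite index subgroup of the units of a number field contains a congruence subgroup. Every subgroup of the units is an intersection of finite index subgroups, so it is closed in the congruence topology. Thus $u_k\in\epsilon_k^\Z v_k$ for all $k$, and $u\in Av$. This is a contradiction.
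\end{proof}

For $n\geq3$ the group $\Gamma(n)$ is torsion free. Let $T_n=(A\cap\Gamma(n))\backslash X$, a flat torus mapping to $\Gamma(n)\backslash D$.

\begin{prp}\label{push}
Let $u\in L$ have $u\cdot u=c\cdot c$. There is $n_0\geq 3$ such that, for all multiples $n$ of $n_0$:
\begin{enumerate}
\item if $Y_u$ is disjoint from $X$, then $\langle w(\Gamma(n)u),T_n\rangle=0$;
\item if $Y_u$ crosses $X$, then $\langle w(\Gamma(n)u),T_n\rangle\neq0$.
\end{enumerate}
\end{prp}
\begin{proof}
Apply Lemma \ref{closed} to each of the finitely many $A$-orbits in $S$ that do not contain $u$. We get $n_0\geq 3$ such that $u+n_0L$ misses all of them. If $n_0$ divides $n$, then $\Gamma(n)u\subset u+n_0L$, so
\[
\Gamma(n)u\cap S\subset Au\cap S.
\]
In case (1) the right side is empty, and there are no intersections. In case (2) the left side contains $u$. By Lemma \ref{cross}, all the intersections are transverse and have one sign.
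\end{proof}

\section{Smooth families and walls}
\begin{prp}\label{vanish}
Let $B$ be a closed oriented $p$-manifold, and $E\to B$ a smooth bundle with fibre $M$ whose monodromy on $L$ lies in a torsion free subgroup $\Lambda<\Gamma$. Let $\cO$ be a $\Lambda$-invariant set of characteristic vectors of square $\sigma+8$. Then $\langle w(\cO),B\rangle=0$.
\end{prp}
\begin{proof}
We use the standard analysis of the Seiberg--Witten equations. See \cite{morgan} for a single manifold and \cite{LL} for families.

Choose metrics on the fibres $M_b$, and take $\cP_B$ to be the bundle of self-dual harmonic forms. Since $M$ is simply connected, a point $(b,v)\in B_\cO$ determines a spin$^c$ structure on $M_b$ with first Chern class $v$, up to isomorphism. Let $\eta$ be a family of self-dual $2$-forms on the fibres, parametrized by $B_\cO$, with $|\eta|\leq1$. Let $\cM\to B_\cO$ be the parametrized space of gauge equivalence classes of solutions of
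\[
D_{\mathcal A}\phi=0,\qquad F_{\mathcal A}^++i\eta=q(\phi).
\]
Locally on $B_\cO$ the spin$^c$ structures can be chosen to vary smoothly, and two such choices are identified up to gauge transformations. So $\cM$ is well defined.

\emph{Compactness.} The metrics form a compact family. The Weitzenb\"ock formula therefore bounds $|\phi|$, and hence $|F_{\mathcal A}^+|$, by a constant independent of $(b,v)$ and $\eta$. This bounds $|v^+|$ at every point over which there is a solution. As $|v^+|$ is proper, $\cM$ lies over a fixed compact subset of $B_\cO$. The usual compactness theorem now shows that $\cM$ is compact.

\emph{Reducibles.} Let $\eta^h$ be the harmonic part of $\eta$, and put $s=2\pi v^+-\eta^h$. Since $b_1(M)=0$, there is one reducible solution over each zero of $s$, and there are no others. For generic $\eta$ the zeros of $s$ are nondegenerate. Their signed number is $\langle w(\cO),B\rangle$.

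The Dirac operator has complex index $(v\cdot v-\sigma)/8=1$. Adding a small term $d^+a$ to $\eta$ leaves $s$ unchanged and shifts the reducible connection by a multiple of $a$. For generic $a$, the Dirac operator at each of the finitely many reducibles is then onto, with kernel $\C$. These conditions are open, and a further small perturbation makes the irreducible part of $\cM$ regular. Its dimension is
\[
\dim B+2-(1+b^+)=1.
\]
It is oriented by the orientations of $B$ and $\cP_B$ and the complex structure on spinors.

\emph{The ends.} Near a reducible over $(b,v)$, put the connection in Coulomb gauge. The remaining symmetry is the circle of constant gauge transformations. On the fibre, the linearized equations have kernel $\C$ and cokernel $\cP_b$. So the nearby solutions are the zeros of a circle-invariant Kuranishi map
\[
\kappa:U\times\{|z|<\varepsilon\}\to\cP_b.
\]
Here $U$ is a neighborhood of $(b,v)$ over which $\cP_B$ has been trivialized, and $\kappa(\cdot,0)$ is a fixed nonzero multiple of $s$.

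Since $ds$ is invertible, the zero set is a graph over the disc. Its quotient by the circle is a half-open interval that ends at the reducible. The orientation of the graph differs from the complex orientation of the disc by the sign of $\det ds$, times a sign depending only on conventions.

Thus $\cM$ is a compact oriented $1$-manifold whose boundary, counted with signs, is $\pm\langle w(\cO),B\rangle$. This number must be zero.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{growth}}\label{proofs}
Reversing the orientation of $M$ if necessary, we may assume $\sigma<-8$. Take $c$, $X$ and $A$ from Lemma \ref{exist}. Every vector in $\Gamma c$ is characteristic and has square $\sigma+8$.

\begin{proof}[Proof of Theorem \ref{main}]
A homotopy section over a finite index subgroup of $A$ gives a smooth $M$-bundle over a $p$-torus $B$. Choose $n$ as in Proposition \ref{push}(2), with $u=c$. After passing to a finite cover, $B$ covers $T_n$. Then $\langle w(\Gamma(n)c),B\rangle\neq0$, which contradicts Proposition \ref{vanish}. For the last sentence of the theorem, a finite index subgroup of $\OO(L)$ meets $A$ in a finite index subgroup.
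\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Take the $\gamma_i$ from Proposition \ref{pattern}. Let $T^i$ be the torus in $\Gamma(n)\backslash D$ covered by $\gamma_iX$, and put $w_j=w(\Gamma(n)\gamma_jc)$. Apply Proposition \ref{push} to the vectors $\gamma_i^{-1}\gamma_jc$ with $i\leq j$. For all multiples $n$ of some $n_0$, the matrix $\langle w_j,T^i\rangle$ is triangular with nonzero diagonal.

By Thom's theorem, $H_p(B\Diff(M;n);\Q)$ is spanned by smooth bundles over closed oriented manifolds. By Proposition \ref{vanish}, each $w_j$ vanishes on its image. So $T^1,\dots,T^N$ are independent in the cokernel.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Two diffeomorphisms that commute up to isotopy are the monodromies of a bundle over the $2$-torus. So (1) follows from Theorem \ref{main}. For the K3 surface, $p=3$ and $\sigma=-16$. The image of $\Mod(M)$ is $\Gamma$, and $\Mod(M)\to\Gamma$ has a section \cite{BK}. The image of $A$ under this section is the subgroup required in (2).
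\end{proof}

\section{Rational surfaces}
We prove Theorem \ref{rational}. The case $q\geq10$ follows from Theorem \ref{main}, and for $q\leq1$ the group $\OO(L)$ is finite.

\subsection*{A right-angled reflection group}
For $2\leq q\leq8$, realize $M$ as a del Pezzo surface, and let $G$ be the trivial group. For $q=9$, realize $M$ as a generic rational elliptic surface, and let $G$ be its Mordell--Weil group. Then $G\cong E_8$ acts on $M$ by automorphisms. It permutes the $(-1)$-curves simply transitively, and two of these curves are disjoint exactly when they differ by a root of $E_8$.

Let $\mathcal E$ be the set of $(-1)$-curves. For distinct $C,C'\in\mathcal E$ we have $C\cdot C'\geq0$, with equality exactly when they are disjoint. So their walls in the hyperbolic space $D$ are orthogonal or disjoint. The reflections $r_C$ therefore generate a right-angled Coxeter group $R$, with defining relations
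\[
r_C^2=1,\qquad r_Cr_{C'}=r_{C'}r_C\quad\mbox{if }C\cap C'=\emptyset .
\]
Its chamber is the nef cone of $M$. This cone is rational polyhedral for $q\leq8$, and for $q=9$ it has a rational polyhedral fundamental domain for $G$ \cite{GM}. So $R\rtimes G$ has finite covolume, and hence finite index in $\OO(L)$.

\subsection*{The lift}
Each $r_C$ is induced by a diffeomorphism $f_C$ supported in an arbitrarily small neighborhood of $C$. It is obtained from complex conjugation on $\CPb$ by an isotopy that makes it the identity on a ball. Each curve is disjoint from only finitely many others. So we can choose the $f_C$ equivariantly under $G$, with disjoint supports whenever the curves are disjoint.

Color $\mathcal E$ with finitely many colors so that disjoint curves have different colors. For $q\leq8$, give each curve its own color. For $q=9$, use the orbits of $2G$. To a word $r_{C_1}\cdots r_{C_m}$ assign the diffeomorphism
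\[
f_{C_1}^{\,\varepsilon_1}\cdots f_{C_m}^{\,\varepsilon_m},\qquad
\varepsilon_j=(-1)^{\#\{i<j\,\mid\,C_i\text{ has the color of }C_j\}} .
\]
(Alternating exponents are the device used to compare right-angled Coxeter and Artin groups, as in \cite{DJ}.) Neither defining relation changes this diffeomorphism, so it depends only on the element of $R$. It induces that element on $L$.

Let $R'<R$ be the finite index subgroup in which each color occurs an even number of times. On $R'$ the assignment is a homomorphism, and it is equivariant under $2G$. So it extends to a splitting over $R'\rtimes2G$. \qed

\section{A cycle inside a wall}
We prove Theorem \ref{rf}. Let $Z$ be the Milnor fibre of $x^2+y^3+z^7$. Its intersection lattice $L_0$ is even and unimodular of signature $(2,10)$. Its boundary $\Sigma(2,3,7)$ is $+1$ surgery on the figure-eight knot. Cap it off with the orientation-reversed trace of this surgery. The result is a closed, simply connected manifold $M$ with
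\[
L=L_0\oplus\Z c,\qquad c\cdot c=-1,\qquad \sigma=-9.
\]
By Freedman's theorem, $M$ is homeomorphic to $2\CP\#11\CPb$. The vector $c$ is characteristic, and $c\cdot c=\sigma+8$. Its wall $Y_c$ is the symmetric space of $L_0$. Put $\Gamma_0=\Gamma\cap\OO(L_0)$.

\subsection*{A central extension}
Let $\Omega$ be a component of
\[
\{\omega\in L_0\otimes\C\mid\omega\cdot\omega=0,\ \omega\cdot\overline\omega>0\}.
\]
It is the bundle of nonzero vectors in $\cP|_{Y_c}$, so $\pi_1\Omega=\Z$. Let $\Omega^\circ$ be the complement in $\Omega$ of the hyperplanes $\delta^\perp$ with $\delta\in L_0$ and $\delta\cdot\delta=-2$. Let $V\cong\C^{11}$ be the space of polynomials
\[
x^2+y^3+z^7+\sum t_{ij}\,y^iz^j\qquad(i\leq1,\ j\leq5,\ (i,j)\neq(1,5)),
\]
and let $\Delta\subset V$ be the discriminant. We use the following theorem of Brieskorn \cite{bri} and Looijenga \cite{loo}.
\begin{itemize}
\item The period map identifies the monodromy covering of $V\setminus\Delta$ with $\Omega^\circ$, and the deck group with $\Gamma_0$. A small loop around a hyperplane $\delta^\perp$ maps to the square of a meridian of $\Delta$.
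\end{itemize}

By weighted homogeneity, $\pi_1(V\setminus\Delta)$ can be computed in a small ball about $0$. There the family of Milnor fibres is trivial along the boundary. Extending monodromies by the identity gives a homomorphism $\pi_1(V\setminus\Delta)\to\Mod(M)$.

A meridian goes to a Dehn twist in a $(-2)$-sphere, whose square is smoothly isotopic to the identity \cite{sei}. Loops around the hyperplanes normally generate the kernel of $\pi_1\Omega^\circ\to\pi_1\Omega$. So the homomorphism factors through a map $\mu:\widetilde\Gamma_0\to\Mod(M)$, where
\[
1\to\langle\zeta\rangle=\pi_1\Omega\to\widetilde\Gamma_0\to\Gamma_0\to1
\]
is the group of lifts of $\Gamma_0$ to the universal cover of $\Omega$. This extension is central, and its class is the Euler class of $\cP$.

\begin{lem}\label{order}
The mapping class $\mu(\zeta)$ has infinite order.
\end{lem}
\begin{proof}
Suppose that $\mu(\zeta)^k=1$ with $k\geq1$. By Meyer's theorem, $L_0\otimes\Q$ contains the anisotropic form $x^2+y^2-3z^2$. This gives a closed oriented hyperbolic surface $B$ with $\pi_1B<\Gamma_0$, whose universal cover is a totally geodesic plane in $Y_c$. Along this plane $\cP$ is the tangent bundle. So $\cP_B$ has Euler number $\pm\chi(B)\neq0$.

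After passing to a finite cover, $k$ divides this Euler number. Then $\pi_1B$ lifts to $\widetilde\Gamma_0/\langle\zeta^k\rangle$, and so to $\Mod(M)$. Since $B$ is a surface, the lift is the monodromy of a smooth $M$-bundle over $B$. The section $c^+$ vanishes identically, so $\langle w(\{c\}),B\rangle$ is the Euler number of $\cP_B$. This contradicts Proposition \ref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rf}]
Deligne \cite{del} proved that every finite index subgroup of the preimage of $\Sp_4\Z$ in the universal cover of $\Sp_4\R$ contains twice the generator of $\pi_1(\Sp_4\R)=\Z$.

The group $\Sp_4\Z$ acts on the sum of two hyperbolic planes and $\langle-2\rangle$, through $\Sp_4\R\to\mathrm{SO}(2,3)$. This lattice embeds primitively in $L_0$. The action on its discriminant group $\Z/2$ is trivial, so we get a homomorphism $\Sp_4\Z\to\Gamma_0$. The maximal compact subgroup $\mathrm U(2)$ rotates a positive plane by the determinant. Hence the lifted homomorphism to $\widetilde\Gamma_0$ takes a generator of $\pi_1(\Sp_4\R)$ to a nonzero power of $\zeta$.

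So a fixed nonzero power of $\mu(\zeta)$ dies in every finite quotient of $\Mod(M)$. By Lemma \ref{order}, it is not trivial.
\end{proof}

\section{Questions}
\begin{itemize}
\item (Small signature) Suppose $p\geq2$ and $|\sigma|\leq8$. Vectors of square $\sigma+8$ then have no walls. Is there a homotopy section over a finite index subgroup, for example when $M$ is a connected sum of copies of $S^2\times S^2$?
\item (Other walls) For the K3 surface, is the kernel of $H^3(\Gamma(n);\Q)\to H^3(B\Diff(M;n);\Q)$ spanned by walls of vectors of square $-2$?
\item (Homeomorphisms) Does a finite index subgroup of the group $A$ in Theorem \ref{main} act on $M$ by homeomorphisms, inducing its given action on $L$?
\item (Smooth structures) Is the manifold in Theorem \ref{rf} diffeomorphic to $2\CP\#11\CPb$?
\end{itemize}

\end{document}
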